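\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\s}{\mathfrak s}
\newcommand{\us}{\underline{\mathfrak s}}
\newcommand{\spinc}{\mathrm{spin^c}}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\SWFR}{\mathit{SWF}_{\Z_2}}
\newcommand{\HMto}{\check{\mathit{HM}}}
\newcommand{\HMRto}{\check{\mathit{HMR}}}
\newcommand{\HFhat}{\widehat{\mathit{HF}}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tR}{\widetilde{\R}}

\title{Real Seiberg--Witten Floer theory reduces to graph manifolds}
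\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a three-manifold with an involution and no anti-invariant first cohomology, we construct an aspherical graph manifold with the same real Seiberg--Witten Floer homotopy type. At the prime $2$, the ordinary Floer homotopy type of every rational homology sphere also arises in this way. The real Floer theory of graph manifolds therefore contains the mod $2$ Heegaard Floer homology and the Fr\o yshov invariants of all rational homology spheres. We also obtain a spectral sequence from Khovanov homology for every surgery presentation, and Smith-type inequalities which persist under equivariant surgery.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a closed oriented three-manifold with an orientation-preserving involution $\iota$ and a real $\spinc$ structure $\s$. The invariant solutions of the Seiberg--Witten equations give rise to Li's real monopole Floer homology $\mathit{HMR}^\circ$ \cite{Li}. They also give the real Floer homotopy type $\SWFR(Y,\iota,\s)$ of Konno, Miyazawa and Taniguchi \cite{KMT,Miy}, provided that the $(-1)$-eigenspace $H^1_-(Y)$ of $\iota^*$ on $H^1(Y;\R)$ vanishes. Xiao \cite{Xiao} proved that the first invariant is the Borel homology of the second.

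These invariants are hard to compute, and much of what is known concerns graph manifolds. In the ordinary theory, N\'emethi's lattice homology \cite{Nem} computes the Heegaard Floer homology of plumbing trees \cite{Zem}, and it lifts to the Floer homotopy type for almost rational trees \cite{DSS}. Real versions, for the complex conjugation on a plumbing, appear in \cite{KPT,Jo}. One might expect graph manifolds to account for only a small part of the theory. We prove that they account for every real Floer homotopy type. Let $P$ denote a pair of pants and $\Sigma(L)$ the double cover of $S^3$ branched over a link $L$.

\begin{thm}\label{thm:main}
Let $(Y,\iota)$ be a closed connected real three-manifold with $H^1_-(Y)=0$. The involution is allowed to be free. Then there are a link $L\subset S^3$ with $\det(L)\neq0$ and a closed connected real three-manifold $(G,\iota_G)$ with $H^1_-(G)=0$ which have the following properties.
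\begin{enumerate}
\item $G$ is a union of copies of $P\times S^1$ glued along their boundary tori. The involution preserves each copy and acts on it by a reflection in each factor. In particular, $G$ is an aspherical graph manifold.
\item For every real $\spinc$ structure $\s$ on $Y$ there are real $\spinc$ structures $\s_L$, $\s_G$ and $\Z_2$-equivariant stable homotopy equivalences
\[
\SWFR(Y,\iota,\s)\simeq\SWFR(\Sigma(L),\iota_L,\s_L)\simeq\SWFR(G,\iota_G,\s_G),
\]
induced by real cobordisms. If $\s$ is a real spin structure, then so are $\s_L$ and $\s_G$, and the equivalences are $\Z_4$-equivariant.
\end{enumerate}
\end{thm}

The manifold $G$ is read off from a braid word for $L$, and the number of pieces is linear in the length of the word and the number of strands. The theorem also reaches manifolds with no symmetry at all. Write $\SWF(Y,\us)$ for Manolescu's spectrum \cite{Man03}.

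\begin{thm}\label{thm:ordinary}
For every rational homology sphere $Y$ there is a real graph manifold $(G,\iota_G)$ as in Theorem \ref{thm:main}(1), with $H^1_-(G)=0$, such that the following holds. For each $\spinc$ structure $\us$ on $Y$ there are a real $\spinc$ structure $\s_G$ and a $\Z_2$-equivariant stable map
\[
\SWF(Y,\us)\longrightarrow\SWFR(G,\iota_G,\s_G)
\]
which is an isomorphism on mod $2$ homology. In particular,
$\widetilde{\mathit{HMR}}(G,\iota_G,\s_G)\cong\HFhat(Y,\us)$.
\end{thm}

Thus the Steenrod operations on $\SWF(Y,\us)$ are those of a graph manifold. The graded $\F[U]$-module $\HMto(Y,\us)$ and its Fr\o yshov invariant can also be recovered from $G$; see Proposition \ref{prop:Froyshov}.

The proof uses a single operation. Let $c$ be a knot in $Y/\iota$ which misses the branch set and has connected preimage. Attach a two-handle along $c$, and extend the double cover over the handle by branching along the cocore. We call the result a \emph{real two-handle}. It adds a circle to the fixed set, and it can change the topology of $Y$ drastically. The real Floer homotopy type changes only by a shift.

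\begin{thm}\label{thm:handle}
Suppose that $Y$ is closed and connected with $H^1_-(Y)=0$, and let $W:Y\to Y'$ be the cobordism given by a real two-handle with any framing. Every real $\spinc$ structure $\s$ on $Y$ extends over $W$. If $\s'$ is the restriction of the extension to $Y'$, then the cobordism map
\[
\Sigma^{-\frac{\sigma(W)}8\tR}\,\SWFR(Y,\iota,\s)\longrightarrow\SWFR(Y',\iota',\s')
\]
is an equivalence. For real spin structures it is a $\Z_4$-equivalence.
\end{thm}

The main new observation is that these handles can remove all hyperbolic pieces. We first use them to turn $Y$ into a hyperelliptic mapping torus. We then attach handles along separating curves in many fibers, which breaks the fiber into tori. The Dehn twists that cross the separating curves become surgeries on composite knots, and these are gluings along tori.

\begin{remark}
The closest earlier work is that of Miyazawa, Park and Taniguchi \cite{MPT}. They proved an excision theorem and a satellite formula, and showed that the real concordance invariants of a knot depend only on its zero surgery. Theorem \ref{thm:handle} extends that circle of ideas. Its proof is the argument familiar from excision, in which a cobordism is composed with its reverse, and Proposition \ref{prop:circle} is a relative form of their surgery formula \cite[Proposition 7.3]{MPT}. For Theorem \ref{thm:ordinary} we pass from $Y$ to $Y\#Y$, as Guth and Manolescu did in real Heegaard Floer theory \cite{GM}.
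\end{remark}

Stopping at the link $L$ and applying Li's spectral sequence \cite{LiKh} gives the following.

\begin{cor}\label{cor:Kh}
Let $Y$ be a rational homology sphere given by integral surgery on a link $J\subset S^3$. There are a knot $K\subset S^3-J$ and a spectral sequence which starts at the reduced Khovanov homology of the mirror of $J\cup K$, and whose limit $\widetilde{\mathit{HMR}}(\Sigma(J\cup K))$ contains $\HFhat(Y)$ as a sum of real $\spinc$ summands.
\end{cor}

Xiao proved $\dim\mathit{HMR}_{\mathrm{red}}\le2\dim\mathit{HM}_{\mathrm{red}}$ and asked whether the factor $2$ is needed. It is not, and by Theorem \ref{thm:handle} one real Floer group bounds the ordinary Floer groups of infinitely many manifolds.

\begin{thm}\label{thm:Smith}
Let $(Y,\iota,\s)$ be a real $\spinc$ rational homology sphere with non-empty fixed set. Let $(Y',\iota',\s')$ be any rational homology sphere obtained from it by a sequence of real two-handles, possibly empty. Denote the lengths of the finite towers in $\HMto(Y',\us')$ by $a_i$, and those in $\HMRto(Y,\iota,\s)$ by $b_j$. Then for every $N\ge1$,
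\[
\sum_j\min(b_j,N)\le\sum_i\min(a_i,N).
\]
In particular, $\dim\mathit{HMR}_{\mathrm{red}}(Y,\iota,\s)\le\dim\mathit{HM}_{\mathrm{red}}(Y',\us')$.
\end{thm}

\begin{remark}
We do not prove the conjectured isomorphism between $\mathit{HMR}^\circ$ and real Heegaard Floer homology $\mathit{HFR}^\circ$ \cite{GM,Xiao}. Nor do we give a closed formula for $\SWFR(G)$. The graph of $G$ has cycles, so the lattice formulas cited above do not apply; see Example \ref{ex:eight}. Theorem \ref{thm:main} reduces the monopole side of the conjectured isomorphism to graph manifolds when $H^1_-=0$. The following statement would do the same for the other side.
\end{remark}

\begin{conjecture}
Real Heegaard Floer homology, with a single base point, is unchanged up to a grading shift by the passage from $(Y,\iota,\s)$ to $(Y',\iota',\s')$ in Theorem \ref{thm:handle}, whenever it is defined for both.
\end{conjecture}

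\subsection{Convention}
Homology has coefficients in $\F=\F_2$, except that $H^*_-(M)$ always means the $(-1)$-eigenspace of $\iota^*$ on $H^*(M;\R)$. A \emph{real manifold} is a compact oriented smooth manifold with an orientation-preserving involution whose fixed set is empty or of codimension two. The $\spinc$ structure underlying $\s$ is written $\us$. The group $\Z_2$ is the group $\{\pm1\}$ of constant real gauge transformations, and $\tR$ is its sign representation.

\subsection{Organization}
Section \ref{sec:review} states the results from gauge theory that we use. Theorem \ref{thm:handle} is proved in Section \ref{sec:handles}. Section \ref{sec:graph} is purely topological and constructs $L$ and $G$. The remaining statements are proved in Section \ref{sec:main}.

\section{Review}\label{sec:review}

\subsection{Real Seiberg--Witten homotopy type}
A \emph{real $\spinc$ structure} is a $\spinc$ structure with an antilinear involution $\tau$ of the spinor bundle which covers $\iota$ and is compatible with Clifford multiplication. Any two differ by a Real line bundle, that is, a Hermitian line bundle with an antilinear involution covering $\iota$. A \emph{real spin structure} is a spin structure with a lift of $\iota$ whose square is $-1$. Composing this lift with the quaternion $j$ gives a real $\spinc$ structure.

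Call a real three-manifold \emph{admissible} if it is closed and connected and $H^1_-(Y)=0$. Poincar\'e duality then gives $H^*_-(Y)=0$ in all degrees. The involution $I=(-\iota^*,\tau)$ acts on the global Coulomb slice and commutes with the Seiberg--Witten flow. For admissible $Y$, the spectrum $\SWFR(Y,\iota,\s)$ is a formal desuspension of the Conley index of a finite-dimensional approximation to the flow on the $I$-fixed subspace \cite{KMT,Miy,MPT}. For a real spin structure, $j$ extends the $\Z_2$-action to a $\Z_4$-action.

We use the normalization in \cite{Xiao}. The correction term is $n\tR$, where
\[
n=\mathrm{ind}_{\C}D^+-\tfrac18(c_1^2-\sigma)
\]
is computed on a $\spinc$ filling. If $Y$ is a rational homology sphere, then $\SWF(Y,\us)$ is a desuspension of a finite complex with an action of $O(2)=\langle S^1,I\rangle$, and $\SWFR(Y,\iota,\s)$ is obtained by taking $I$-fixed points.

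\subsection{Cobordism maps}
We only need a special kind of cobordism. The spectrum of a disjoint union of admissible manifolds is the smash product of their spectra, and that of the empty manifold is $S^0$.

\begin{definition}
A connected real cobordism $W:Y_0\to Y_1$ is \emph{neutral} if each boundary component is invariant and admissible, and $H^*_-(W)=0$.
\end{definition}

By Mayer--Vietoris, gluing two neutral cobordisms along a boundary component gives a neutral cobordism. The first Chern class of a real $\spinc$ structure is anti-invariant, so on a neutral cobordism it is torsion. The real relative Bauer--Furuta invariant therefore has the form
\[
\Psi(W):\Sigma^{-\frac{\sigma(W)}8\tR}\,\SWFR(Y_0)\longrightarrow\SWFR(Y_1).
\]
It is defined up to automorphisms of the equivariant sphere spectrum, which we call \emph{units}. We use the following two properties; see \cite{Miy,MPT} and \cite[Section 5]{Kuh}.

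\begin{thm}\label{thm:gluing}
For neutral real $\spinc$ cobordisms:
\begin{enumerate}
\item the map of a product $Y\times[0,1]$ is the identity, up to a unit;
\item if an outgoing boundary component of $W$ is glued to an incoming boundary component of $W'$, then $\Psi(W\cup W')$ is, up to a unit, the composite of $\Psi(W)$ and $\Psi(W')$, each smashed with the identity on the remaining factors.
\end{enumerate}
For real spin structures both statements hold $\Z_4$-equivariantly.
\end{thm}

These are the real forms of the same two properties of the ordinary relative invariant, for connected cobordisms with $b_1=0$ whose boundary components are rational homology spheres. For that theory see \cite{Man03,Man07,Kha,KLS}. We use it in Proposition \ref{prop:double}.

\subsection{Floer homologies}
For a rational homology sphere, Lidman and Manolescu \cite{LM} proved
\begin{equation}\label{eq:LM}
\HMto_*(Y,\us)\cong\tH^{S^1}_*(\SWF(Y,\us)),\qquad
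\HFhat(Y,\us)\cong\tH_*(\SWF(Y,\us)),
\end{equation}
where the second isomorphism also uses \cite{KLT}. For admissible $Y$ with non-empty fixed set, Xiao \cite{Xiao} proved
\begin{equation}\label{eq:Xiao}
\HMRto_*(Y,\iota,\s)\cong\tH^{\Z_2}_*(\SWFR(Y,\iota,\s)),\qquad
\widetilde{\mathit{HMR}}_*(Y,\iota,\s)\cong\tH_*(\SWFR(Y,\iota,\s)).
\end{equation}
The isomorphisms on the left are isomorphisms of modules over $\F[U]$ and $\F[v]$, respectively. Each of these modules is the sum of one infinite tower and finitely many finite towers $\F[U]/U^a$ or $\F[v]/v^b$. The finite towers make up the reduced group. We use \eqref{eq:Xiao} to give $\HMRto$ an absolute grading.

\section{Real two-handles}\label{sec:handles}

\subsection{Construction}
Let $(Y,\iota)$ be a closed connected real three-manifold. The quotient $\bar Y$ is a closed oriented three-manifold containing a branch link $B$, possibly empty. A knot $c\subset\bar Y-B$ is \emph{odd} if its preimage in $Y$ is connected.

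A framing identifies a neighborhood of an odd knot with $S^1\times D^2$. The preimage is a solid torus $N=S^1\times D^2$ with covering map $(z,w)\mapsto(z^2,w)$ and involution $(z,w)\mapsto(-z,w)$.

\begin{definition}
The \emph{real two-handle} along the framed odd knot $c$ is the cobordism
\[
W=(Y\times[0,1])\cup_{N\times\{1\}}(D^2\times D^2):Y\to Y',
\]
with the involution $(z,w)\mapsto(-z,w)$ on the handle.
\end{definition}

The quotient of $Y'$ is the result of surgery on $c$. Its branch link is the union of $B$ and the core of the surgery torus.

\begin{lem}\label{lem:extend}
Suppose that $Y$ is admissible.
\begin{enumerate}
\item $Y'$ is admissible and $W$ is neutral.
\item Every real $\spinc$ structure on $Y$ extends over $W$, and so does every real spin structure.
\item If extensions of $\s_1$ and $\s_2$ are isomorphic on $Y'$, then $\s_1\cong\s_2$.
\end{enumerate}
\end{lem}

\begin{proof}
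(1) The groups $H_*(W,Y;\R)$ and $H_*(W,Y';\R)$ are generated by the core and the cocore. The involution preserves both disks and their orientations. Hence $H^*_-(Y)\cong H^*_-(W)\cong H^*_-(Y')$, and the first of these is zero.

(2) Every Real line bundle on $N$ is trivial. Indeed, $N$ retracts equivariantly to a circle with the antipodal map. Choose a unit section over a half circle whose end values are exchanged by the Real structure, and extend it by symmetry. It follows that all real $\spinc$ structures on $N$ are isomorphic. The handle has a real spin structure, since a rotation by $\pi$ lifts with order four. We can therefore glue the associated real $\spinc$ structure to any given one on $Y$.

Of the two spin structures on $N$, only the one that extends over the handle has a lift of $\iota$ with square $-1$. Both such lifts extend. This proves the statement for real spin structures.

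(3) The Real line bundle $\s_1-\s_2$ is trivial on $Y-\mathrm{int}\,N$ and on $N$. It is given by a clutching function $u:\partial N\to S^1$ with $u\circ\iota=\bar u$. Since $\iota$ acts trivially on $H^1(\partial N;\Z)$, the map $u$ is null-homotopic. Write $u=e^{if}$. Then $f+f\circ\iota$ is a constant in $2\pi\Z$, so $u=\pm e^{if_0}$ with $f_0\circ\iota=-f_0$. The function $f_0$ extends over $N$ with the same symmetry, so the bundle is trivial.
\end{proof}

\subsection{Surgery on an invariant circle}
Consider the two linear involutions of $D^2\times D^3\subset\C\times(\C\times\R)$ given by
\begin{equation}\label{eq:models}
(z,w,t)\mapsto(-z,w,t),\qquad (z,w,t)\mapsto(z,-w,t).
\end{equation}
Either one makes $Z_0=S^1\times D^3$ and $Z_1=D^2\times S^2$ into real manifolds. Orient both so that their boundary is $T=S^1\times S^2$. In both cases the involution acts trivially on the cohomology of $Z_0$, $Z_1$ and $T$. So $T$ is admissible, and $Z_0$ and $Z_1$ are neutral.

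\begin{prop}\label{prop:circle}
Let $X_0=X\cup_TZ_0$ be a neutral cobordism, and let $X_1=X\cup_TZ_1$. Give $X_0$ and $X_1$ real $\spinc$ structures which agree on $X$. Then $X_1$ is neutral, and $\Psi(X_1)=\Psi(X_0)$ up to a unit. The same holds $\Z_4$-equivariantly for real spin structures.
\end{prop}

\begin{proof}
Mayer--Vietoris shows that $X$ and $X_1$ are neutral, and Novikov additivity gives $\sigma(X_0)=\sigma(X)=\sigma(X_1)$.

The product metric on $T$ is invariant and has positive scalar curvature. There are no anti-invariant harmonic one-forms. So the only real critical point is the reducible, and it is non-degenerate. The metric extends over $Z_0$ with positive scalar curvature, and the flat determinant connection extends as a flat connection. Hence the correction term vanishes and $\SWFR(T)\simeq S^0$.

For $i=0,1$, the closed manifold $Z_i\cup_T(-Z_{1-i})$ is $S^4$ with a linear involution. For the round metric, its real monopole map has exactly one zero, at which the linearization is invertible. Its invariant is therefore a unit. By Theorem \ref{thm:gluing}(2), $\Psi(-Z_{1-i})\circ\Psi(Z_i)$ is a unit. The endomorphism ring of $S^0$ is commutative, so $\Psi(Z_i)$ is a unit.

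Now regard $T$ as an incoming boundary component of $X$. Theorem \ref{thm:gluing}(2) gives
\[
\Psi(X_i)=\Psi(X)\circ(\mathrm{id}\wedge\Psi(Z_i))
\]
up to a unit, and the claim follows.
\end{proof}

\subsection{Invariance}
\begin{proof}[Proof of Theorem \ref{thm:handle}]
Extend $\s$ over $W$ by Lemma \ref{lem:extend}, and regard $-W$ as a cobordism from $Y'$ to $Y$.

The five-manifold $W\times[0,1]$ is obtained from a collar on $Y\times[0,1]$ by attaching the handle $D^2\times D^3$, with the first involution in \eqref{eq:models}. The rest of its boundary is $W\cup_{Y'}(-W)$. So this double is obtained from $Y\times[0,1]$ by replacing a copy of $Z_0$ with $Z_1$. Both real $\spinc$ structures are restricted from $W\times[0,1]$, so they agree away from the surgery. By Proposition \ref{prop:circle} and Theorem \ref{thm:gluing}, the composite $\Psi(-W)\circ\Psi(W)$ is an equivalence.

Next view $W$ as a collar on $Y'$ with a handle attached along $D^2\times S^1$. This exchanges the roles of $z$ and $w$. The same argument, with the second involution in \eqref{eq:models}, shows that $\Psi(W)\circ\Psi(-W)$ is an equivalence. Hence $\Psi(W)$ is an equivalence.
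\end{proof}

\section{Relating real three-manifolds to graph manifolds}\label{sec:graph}

\subsection{Reduction to links}
\begin{lem}\label{lem:link}
For every closed connected real three-manifold $(Y,\iota)$ there is a sequence of real two-handles, of total signature zero, from $(Y,\iota)$ to $(\Sigma(L),\iota_L)$ for some link $L\subset S^3$.
\end{lem}

\begin{proof}
If $\iota$ is free, there is an odd knot because $Y$ is connected. After attaching a handle along it, we may assume that $B\ne\emptyset$.

By the Lickorish--Wallace theorem, some framed link in $\bar Y$ has surgery $S^3$. Make this link disjoint from $B$. Pushing a component once across $B$ changes whether it is odd, and does not change the framed isotopy class of the link in $\bar Y$. So we can arrange that all components are odd. Attach real two-handles along them. The new quotient is $S^3$, so the new real manifold is the double branched cover of a link.

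A small meridian of the branch link is odd. With framing $\pm1$, it lifts to an unknot in a ball with framing $\pm2$. The corresponding real two-handle has signature $\pm1$ and leaves the quotient equal to $S^3$. Adding such handles makes the total signature zero.
\end{proof}

\subsection{Surgery on a composite knot}
We recall a standard fact. Let $K_1,K_2$ be disjoint knots in an oriented three-manifold $M$, which may be disconnected. For $i=1,2$, remove a ball which meets $K_i$ in an unknotted arc and misses the other knot. Glue the two boundary spheres so that the remaining arcs join to form a knot $K_1\#K_2$.

\begin{lem}\label{lem:composite}
Any integral surgery on $K_1\#K_2$ gives a manifold obtained from the exterior of $K_1\cup K_2$ in $M$ by identifying its two boundary tori.
\end{lem}

\begin{proof}
Divide the boundary torus around $K_i$ into two meridional annuli $A_i$ and $A_i'$. The exterior of $K_1\#K_2$ is the exterior of $K_1\cup K_2$ with $A_1$ glued to $A_2$, and its new boundary torus is $A_1'\cup A_2'$. Since the surgery is integral, the cores of these annuli are longitudes of the surgery solid torus. That solid torus is therefore a product cobordism from $A_1'$ to $A_2'$, and inserting it glues $A_1'$ to $A_2'$.
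\end{proof}

\subsection{The graph manifold of a braid}
By Alexander's theorem and Markov stabilization, every link is the closure of a braid
\[
\beta=\sigma_{i_1}^{\epsilon_1}\cdots\sigma_{i_m}^{\epsilon_m},\qquad\epsilon_j=\pm1,
\]
on $2g+1$ strands with $g\ge2$. For $1\le k\le g-1$, call a letter $\sigma_{2k+1}^{\pm1}$ a \emph{$k$-rung}. By inserting cancelling pairs, we can arrange that there is a $k$-rung for every such $k$. Let $r$ be the total number of rungs.

\begin{prop}\label{prop:graph}
Let $L$ be the closure of such a braid. There is a sequence of real two-handles, each of signature zero, from $\Sigma(L)$ to a real manifold $G$ which is a union of $2r$ copies of $P\times S^1$ along their boundary tori. The involution preserves each copy and acts on it by a reflection in each factor.
\end{prop}

\begin{proof}
\emph{Step 1: the mapping torus.}
The braid axis is odd. Attach a real two-handle along it with framing zero. Upstairs the attaching curve is the binding of an open book, with the page framing, so the signature is zero.

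The new quotient is $S^2\times S^1$. The branch link is the closed braid on the points $p_1,\dots,p_{2g+1}$, together with $\{p_{2g+2}\}\times S^1$. We take $p_i=i\in\C$ for $i\le2g+1$, and $p_{2g+2}=\infty$. Let $F$ be the double cover of $S^2$ branched at these $2g+2$ points, and let $h$ be its covering involution. Let $\alpha_i\subset F$ be the preimage of the segment $[p_i,p_{i+1}]$ for $1\le i\le2g$.

The generator $\sigma_i$ lifts to the Dehn twist along $\alpha_i$. Choose cyclically ordered times $t_1,\dots,t_m\in S^1$. Our manifold is then obtained from $(F\times S^1,h\times\mathrm{id})$ by surgery on the curves $\alpha_{i_j}\times\{t_j\}$, with framings that differ by $\pm1$ from the fiber framing. In the quotient, each surgery inserts one crossing. We call these the \emph{twist surgeries}.

\emph{Step 2: the remaining handles.}
Choose nested round circles $c_1,\dots,c_{g-1}\subset\C$, centered at $p_1$, such that $c_k$ encloses exactly $p_1,\dots,p_{2k+1}$. The preimage of $c_k$ is a connected separating curve $\gamma_k\subset F$. It meets $\alpha_{2k+1}$ in two points and misses every other $\alpha_i$.

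For each $k$, choose a finite set $S_k\subset S^1$ with exactly one point in each arc between consecutive times of $k$-rungs. Take these sets disjoint from each other and from all the $t_j$. Then each component of $S^1-S_k$ contains the time of exactly one $k$-rung.

The knots $c_k\times\{s\}$, for $s\in S_k$, are odd. Attach real two-handles along all of them with the fiber framing, and call the result $G$. Each lift $\gamma_k\times\{s\}$ bounds a subsurface of its fiber. This subsurface induces the framing and misses all the other attaching curves. So each handle has signature zero.

\emph{Step 3: breaking the fiber into tori.}
All the surgery curves in Steps 1 and 2 are disjoint in $F\times S^1$. To identify $G$, we perform the surgeries of Step 2 first.

Cut $F$ along $\gamma_1,\dots,\gamma_{g-1}$. Cap off the boundary circles with disks, on which $h$ acts by rotation. This gives closed surfaces $F_1,\dots,F_g$. The curve $\gamma_k$ is capped by a disk $D_k\subset F_k$ on one side and by a disk $D_k'\subset F_{k+1}$ on the other. Each $F_k$ is a double cover of a sphere with four branch points, counting the centers of the caps. So each $F_k$ is a torus.

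The curves $\gamma_k\times\{s\}$ lie on the torus $\gamma_k\times S^1$, which induces their framing. Surgery on a curve in a two-sided surface, with the surface framing, can be done in three moves: cut along the surface, attach a three-dimensional two-handle along the curve on each side, and reglue along the compressed surface. Here the two-handles are $D_k\times\nu(s)$ and $D'_k\times\nu(s)$, where $\nu(s)$ is a short interval around $s$.

The surgeries of Step 2 therefore turn $F\times S^1$ into the following manifold. Start with $\bigsqcup_k F_k\times S^1$. For each $k$ and each arc $A$ of $S^1-\nu(S_k)$, remove the balls $D_k\times A$ and $D_k'\times A$, and identify their boundary spheres. There is one such sphere for each rung.

\emph{Step 4: the twist surgeries.}
If the $j$-th letter is not a rung, then $\alpha_{i_j}$ lies in a single $F_k$ and misses the caps. The twist surgeries for these letters turn each $F_k\times S^1$ into a torus bundle $M_k$ over the circle.

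Suppose that the $j$-th letter is a $k$-rung, with $t_j\in A$. The curve $\alpha_{2k+1}$ consists of one arc in $F_k$ and one in $F_{k+1}$. Close them up with diameters of $D_k$ and $D_k'$ to obtain invariant curves $e\subset F_k$ and $e'\subset F_{k+1}$. Each is the preimage of an arc joining two branch points, so each is essential in its torus.

The knots $e\times\{t_j\}$ and $e'\times\{t_j\}$ meet the balls $D_k\times A$ and $D_k'\times A$ in unknotted arcs. No curve belonging to another letter meets these balls. Thus
\[
\alpha_{2k+1}\times\{t_j\}=(e\times\{t_j\})\,\#\,(e'\times\{t_j\}).
\]
By Lemma \ref{lem:composite}, the twist surgery on this knot amounts to drilling out the two summands and gluing the two new boundary tori.

This identification is equivariant. The quotient of the surgery solid torus is the ball containing the crossing. The annuli $A_1'$ and $A_2'$ project to its left and right hemispheres. The two strands of the crossing run monotonically from left to right, so the product structure in Lemma \ref{lem:composite} can be chosen invariant.

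\emph{Step 5: the pieces.}
We have shown that $G$ is obtained from $M_1\sqcup\dots\sqcup M_g$ by drilling out $2r$ essential curves which lie in distinct fibers, and gluing the boundary tori in pairs. Each $M_k$ contains at least one of these curves. Cut $M_k$ along one fiber between each two cyclically consecutive curves.

Each of the resulting $2r$ pieces has the form $(T^2\times[0,1])-\nu(e\times\{\frac12\})$, with involution $h\times\mathrm{id}$. Choose coordinates $(x,y)\in\R^2/\Z^2$ in which $h=-1$ and $e=\{y=0\}$. The piece is the product of the $x$-circle with the complement of a disk in the annulus $(\R/\Z)\times[0,1]$. This is $S^1\times P$, and the involution reflects both factors.
\end{proof}

\section{The reduction of Floer homotopy types}\label{sec:main}

\subsection{Main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:link} and then Proposition \ref{prop:graph}. By Lemma \ref{lem:extend}, every manifold along the way is admissible. In particular $H^1_-(G)=0$. The invariant part of $H^1(\Sigma(L);\R)$ is $H^1(S^3;\R)=0$, so $\Sigma(L)$ is a rational homology sphere and $\det(L)\ne0$. The pieces of $G$ are aspherical and have incompressible boundary, so $G$ is aspherical. This proves (1).

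Extend $\s$ over the handles one at a time. By Theorem \ref{thm:handle}, each handle induces an equivalence, with a shift determined by its signature. The signatures add up to zero from $Y$ to $\Sigma(L)$, and again from $\Sigma(L)$ to $G$. This proves (2).
\end{proof}

\begin{example}\label{ex:eight}
For a braid on three strands, Step 1 already produces a torus bundle. The braids $\sigma_1\sigma_2^{-1}$ and $(\sigma_1\sigma_2)^6\sigma_1\sigma_2^{-1}$ close up to the unknot and to the pretzel knot $P(-2,3,7)$. They have the same image in $SL_2(\Z)$, so they give the same real manifold, namely the zero surgery on the figure-eight knot. Its unique torsion $\spinc$ structure therefore carries two real structures. Their Floer homotopy types have Euler characteristics $\pm1$ and $\pm3$, by Theorem \ref{thm:handle} and Miyazawa's computation for $P(-2,3,7)$ \cite{Miy}. So when the graph has cycles, the underlying $\spinc$ structure does not determine the answer.
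\end{example}

\subsection{The ordinary homotopy type}
Let $Y$ be a rational homology sphere, and let $\iota$ exchange the two copies in $Y\sqcup Y$. Join the two components of $(Y\sqcup Y)\times[0,1]$ by a one-handle $D^1\times D^3$, with the involution
\[
(t,x_1,x_2,x_3)\mapsto(-t,-x_1,x_2,x_3).
\]
This gives a real cobordism $V:Y\sqcup Y\to Y\#Y$. The quotient of $Y\#Y$ is $Y$, and the branch set is an unknot in a ball.

A $\spinc$ structure $\us$ on the first copy of $Y$ and its conjugate on the second form a real $\spinc$ structure. It extends over the handle: choose an isomorphism with the structure of the handle over one attaching ball, and transport it to the other. Let $\s^\#$ be the restriction to $Y\#Y$. Its underlying $\spinc$ structure determines $\us$.

\begin{prop}\label{prop:double}
There is a $\Z_2$-equivariant stable map $\SWF(Y,\us)\to\SWFR(Y\#Y,\iota,\s^\#)$ which is an isomorphism on homology.
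\end{prop}

\begin{proof}
Consider the ordinary relative invariant of $V$,
\[
\Phi:\SWF(Y,\us)\wedge\SWF(Y,\overline{\us})\longrightarrow\SWF(Y\#Y,\us\#\overline{\us}).
\]
The double $V\cup_{Y\#Y}(-V)$ is the interior connected sum of two copies of $Y\times[0,1]$. Gluing along $S^3$ shows that its invariant is an equivalence, so $\Phi$ is injective on homology. By \eqref{eq:LM} and the K\"unneth formula for $\HFhat$ \cite{OS}, the two homology groups have the same finite dimension. Hence $\Phi$ is an isomorphism on homology.

Choose an invariant metric and an invariant base connection on $V$. The double Coulomb slice of \cite{Kha} and the spectral subspaces used for finite-dimensional approximation are then $I$-invariant. Using invariant index pairs, we represent $\Phi$ by a map of finite $O(2)$-complexes. Its mapping cone has trivial reduced mod $2$ homology. By Smith's theorem, so does the $I$-fixed set of the cone. Therefore $\Phi^I$ is an isomorphism on homology.

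On the source, $I$ exchanges the two factors by conjugation. Its fixed set is the diagonal copy of $\SWF(Y,\us)$, with the action of $\Z_2\subset S^1$. The fixed set of the target is $\SWFR(Y\#Y,\iota,\s^\#)$.

It remains to see that $\Phi^I$ has degree zero. Since $b_1(V)=b^+(V)=0$, the linearized operator on forms has neither kernel nor cokernel. On spinors, taking fixed points replaces $\C^n$ by $\tR^n$, both in the Dirac index and in the correction terms. These contributions cancel for $\Phi$, so they cancel for $\Phi^I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ordinary}]
Apply Theorem \ref{thm:main} to $Y\#Y$, and compose the resulting equivalence with the map of Proposition \ref{prop:double}. The last assertion follows from \eqref{eq:LM} and \eqref{eq:Xiao}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Kh}]
Run the proof of Lemma \ref{lem:link} for $Y\#Y$, using the link in $Y$ dual to $J$ and omitting the signature correction. The new branch circles form the link $J$, and the original branch circle becomes a knot $K$.

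By Theorem \ref{thm:handle}, Proposition \ref{prop:double}, \eqref{eq:LM} and \eqref{eq:Xiao}, each $\HFhat(Y,\us)$ is isomorphic to the summand of $\widetilde{\mathit{HMR}}(\Sigma(J\cup K))$ in one real $\spinc$ structure. Different $\us$ give different summands by Lemma \ref{lem:extend}(3). Finally, Li \cite{LiKh} constructed, for every based link, a spectral sequence from the reduced Khovanov homology of its mirror to $\widetilde{\mathit{HMR}}$ of its double branched cover.
\end{proof}

\subsection{Fr\o yshov-type invariants}
Let $d(Y,\iota,\s)$ be the lowest degree of the infinite tower in $\tH_*^{\Z_2}(\SWFR(Y,\iota,\s))$. Let $d(Y,\us)$ be the lowest degree of the infinite tower in $\HMto(Y,\us)$.

\begin{prop}\label{prop:Froyshov}
In Theorem \ref{thm:main}, $d(G,\iota_G,\s_G)=d(Y,\iota,\s)$. In Theorem \ref{thm:ordinary}, the module $\HMRto(G,\iota_G,\s_G)$ is obtained from $\HMto(Y,\us)$ by replacing each $U$-tower of length $a\le\infty$ with a $v$-tower of length $2a$ and the same lowest degree. In particular, $d(G,\iota_G,\s_G)=d(Y,\us)$.
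\end{prop}

\begin{proof}
The first claim holds because the equivalence in Theorem \ref{thm:main} has no shift.

For the second, put $X=\SWF(Y,\us)$. An equivariant map which is an isomorphism on homology is also one on Borel homology. So $\HMRto(G,\iota_G,\s_G)\cong\tH^{\Z_2}_*(X)$. The $\Z_2$-Borel construction of $X$ is a circle bundle over the $S^1$-Borel construction. The class $v$ restricts to a generator on each fiber, and $U$ pulls back to $v^2$. By the Leray--Hirsch theorem,
\[
\tH^*_{\Z_2}(X)\cong\tH^*_{S^1}(X)\otimes_{\F[U]}\F[v].
\]
Dualizing and applying \eqref{eq:LM} gives the claim.
\end{proof}

\subsection{Smith-type inequalities}
We use the truncated Borel constructions of Lidman and Manolescu \cite{LMcover}, as does \cite{Xiao}. The factor $2$ disappears because we divide by $S^1$ before applying Smith's inequality.

\begin{proof}[Proof of Theorem \ref{thm:Smith}]
By Theorem \ref{thm:handle} and \eqref{eq:Xiao}, the lengths $b_j$ are the same for $(Y,\iota,\s)$ and $(Y',\iota',\s')$. So we may assume that $Y'=Y$. Let $X$ be a finite $O(2)$-complex representing a suspension of $\SWF(Y,\us)$. Let $I$ act on $\C^N$ by conjugation, and put
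\[
Q_N=(X\wedge S(\C^N)_+)/S^1.
\]
The cofibration $S(\C^N)_+\to S^0\to(\C^N)^+$ gives an exact sequence
\[
\cdots\to\tH_*(Q_N)\to\tH^{S^1}_*(X)\xrightarrow{U^N}\tH^{S^1}_{*-2N}(X)\to\cdots.
\]
On the infinite tower, $U^N$ is onto and has kernel of dimension $N$. On a tower of length $a$, its kernel and cokernel both have dimension $\min(a,N)$. Hence
\[
\dim\tH_*(Q_N)=N+2\sum_i\min(a_i,N).
\]

The involution $I$ descends to $Q_N$, and $S^1$ acts freely on $X\wedge S(\C^N)_+$ away from the base point. Suppose that $Ix=ux$ with $u\in S^1$. Since $I(\lambda x)=\bar\lambda ux$, the $I$-fixed points in the orbit of $x$ are exactly the two points $\lambda x$ with $\lambda^2=u$. Therefore
\[
Q_N^I=(X^I\wedge S(\tR^N)_+)/\Z_2.
\]
The same exact sequence, with $v^N$ in place of $U^N$, gives
\[
\dim\tH_*(Q^I_N)=N+2\sum_j\min(b_j,N).
\]
Smith's inequality $\dim\tH_*(Q_N^I)\le\dim\tH_*(Q_N)$ now proves the theorem. For large $N$, the two sums are the dimensions of the reduced groups.
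\end{proof}

\begin{thebibliography}{99}

\bibitem{DSS} I. Dai, H. Sasahira and M. Stoffregen, \emph{Lattice homology and Seiberg--Witten--Floer spectra}, arXiv:2309.01253.

\bibitem{GM} G. Guth and C. Manolescu, \emph{Real Heegaard Floer homology}, arXiv:2504.09034.

\bibitem{Jo} W. Jo, \emph{Real Fr\o yshov invariants and lattice homology}, arXiv:2611.24670.

\bibitem{KPT} S. Kang, J. Park and M. Taniguchi, \emph{Cables of the figure-eight knot via real Fr\o yshov invariants}, arXiv:2405.09295.

\bibitem{Kha} T. Khandhawit, \emph{A new gauge slice for the relative Bauer--Furuta invariants}, Geom. Topol. 19 (2015).

\bibitem{KLS} T. Khandhawit, J. Lin and H. Sasahira, \emph{Unfolded Seiberg--Witten Floer spectra, II: Relative invariants and the gluing theorem}, J. Differential Geom. 124 (2023).

\bibitem{KMT} H. Konno, J. Miyazawa and M. Taniguchi, \emph{Involutions, links, and Floer cohomologies}, J. Topol. 17 (2024).

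\bibitem{Kuh} J. Kuhrman, \emph{Tubing the Miyazawa invariant}, arXiv:2612.20279.

\bibitem{KLT} \c C. Kutluhan, Y.-J. Lee and C. H. Taubes, \emph{$\mathrm{HF}=\mathrm{HM}$, I--V}, Geom. Topol. 24 (2020).

\bibitem{Li} J. Li, \emph{Monopole Floer homology and real structures}, arXiv:2211.10768.

\bibitem{LiKh} J. Li, \emph{Real monopoles and a spectral sequence from Khovanov homology}, arXiv preprint (2024).

\bibitem{LM} T. Lidman and C. Manolescu, \emph{The equivalence of two Seiberg--Witten Floer homologies}, Ast\'erisque 399 (2018).

\bibitem{LMcover} T. Lidman and C. Manolescu, \emph{Floer homology and covering spaces}, Geom. Topol. 22 (2018).

\bibitem{Man03} C. Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003).

\bibitem{Man07} C. Manolescu, \emph{A gluing theorem for the relative Bauer--Furuta invariants}, J. Differential Geom. 76 (2007).

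\bibitem{Miy} J. Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in $4$-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem{MPT} J. Miyazawa, J. Park and M. Taniguchi, \emph{A satellite formula for real Seiberg--Witten Floer homotopy types}, arXiv preprint (2025).

\bibitem{Nem} A. N\'emethi, \emph{Lattice cohomology of normal surface singularities}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem{Xiao} Y. Xiao, \emph{The equivalence between two real Seiberg--Witten Floer homologies}, arXiv preprint (2025).

\bibitem{Zem} I. Zemke, \emph{The equivalence of lattice and Heegaard Floer homology}, Duke Math. J. 174 (2025).

\end{thebibliography}
\end{document}
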